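\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\term}[1]{\textbf{\emph{#1}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\asl}{\widehat{\mathfrak{sl}}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CT}{CT}

\title{The Lam--Postnikov--Pylyavskyy inequalities in affine type A}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Affine Lie algebra, tensor product multiplicity, Schur positivity, Frobenius splitting}

\begin{document}

\begin{abstract}
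We prove the Schur positivity conjecture of Lam--Postnikov--Pylyavskyy and Chari--Fourier--Sagaki for the affine Lie algebra $\asl_n$, in every rank and at all levels. If two dominant weights are replaced by two others with the same sum that are at least as close to each other along every real root, then no multiplicity in the tensor product decreases. The individual levels may change. We show that the spaces of leading terms of the two multiplicity spaces are nested, by applying the Cartier operator to products of minors of a periodic matrix. Okounkov's log-concavity for affine characters and Speyer's theorem for $\mathfrak{sl}_n$ are special cases.
\end{abstract}

\maketitle

\section{Introduction}

Okounkov \cite{Oko97} conjectured that $s_{(\lambda+\mu)/2}^2-s_\lambda s_\mu$ is a nonnegative sum of Schur functions. Lam, Postnikov and Pylyavskyy \cite{LPP07} proved this and proposed a much stronger conjecture, which was recorded by Dobrovolska and Pylyavskyy \cite{DP07}. In the form given to it by Chari, Fourier and Sagaki \cite{CFS14}, it concerns dominant weights of a simple Lie algebra such that
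\begin{equation}\label{eq:order}
\begin{gathered}
\lambda+\mu=\lambda'+\mu',\\
\min\{\lambda(\alpha^\vee),\mu(\alpha^\vee)\}\le\min\{\lambda'(\alpha^\vee),\mu'(\alpha^\vee)\}
\end{gathered}
\end{equation}
for every positive real root $\alpha$. It predicts that $V(\lambda)\otimes V(\mu)$ embeds in $V(\lambda')\otimes V(\mu')$.

Dobrovolska and Pylyavskyy showed for $\mathfrak{sl}_n$ that every constituent of the first product occurs in the second. Chari, Fourier and Sagaki, who were motivated by the fusion products of Feigin and Loktev \cite{FL99}, proved the embedding for $\mathfrak{sl}_3$ and for multiples of a minuscule weight. Speyer \cite{Spe26} recently settled the conjecture for $\mathfrak{sl}_n$. He introduced a new polyhedral model for Littlewood--Richardson coefficients and applied discrete convexity to it.

Condition \eqref{eq:order} makes sense for every Kac--Moody algebra, but to our knowledge the conjecture has not been established for any algebra of infinite type. Two new features appear already for $\asl_n$. A tensor product has infinitely many constituents, whose generating functions are the coset characters of Goddard, Kent and Olive \cite{GKO86}. Moreover, \eqref{eq:order} allows level to pass from one factor to the other, so the conjecture compares characters of different cosets.

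In this paper, we prove the conjecture for $\asl_n$ (Theorem~\ref{thm:main}). We realize each multiplicity space as a space of polynomials on a unipotent loop group, and we show that every leading term at the identity that occurs for $(\lambda,\mu)$ also occurs for $(\lambda',\mu')$. Inversion in the group exchanges $\lambda$ and $\mu$ and preserves leading terms up to sign. To interpolate between a polynomial and its image under inversion, we multiply large powers of the two and extract an approximate $p$th root in characteristic $p$.

This root extraction is a Frobenius splitting in the sense of Mehta and Ramanathan \cite{MR85}. Splittings that vanish to maximal order were introduced by Lakshmibai, Mehta and Parameswaran \cite{LMP98} in connection with Wahl's conjecture, and Lauritzen and Thomsen \cite{LT11} constructed them in finite type A from products of minors. We use a periodic product of minors. This product leaves no room for the rounding errors that arise when the levels change. We create the room in Proposition~\ref{prop:slack}, using the determinant of a loop, the log-convexity of moment sequences, and a theorem of Duistermaat and van der Kallen \cite{DK98}.

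Our construction is specific to type A, and we make no claim about the other affine types. It uses no Littlewood--Richardson rule, and it gives an independent proof of Speyer's theorem.

\section{Multiplicity spaces}

Fix $n\ge2$, and index the simple roots $\alpha_i$ of $\asl_n$ by $i\in\Z/n\Z$. The null root is $\delta=\alpha_1+\cdots+\alpha_n$. The positive real roots are the sums $\alpha_a+\cdots+\alpha_{b-1}$ with $a<b$ and $n\nmid b-a$. The \term{labels} of a weight $\lambda$ are the numbers $\lambda_i=\lambda(\alpha_i^\vee)$, and their sum is its \term{level}.

For dominant integral $\lambda$ and $\mu$, the product $V(\lambda)\otimes V(\mu)$ of irreducible highest weight modules is a direct sum of modules $V(\lambda+\mu-\beta)$, where $\beta$ is a nonnegative integer combination of simple roots \cite[\S10.7]{Kac90}. We write $c_{\lambda,\mu}(\beta)$ for the multiplicity. It is finite and depends on $\lambda$ and $\mu$ only through their labels, so we often identify a weight with its vector of labels in $\Z^n$. Let $\omega_i$ be the $i$th unit vector and let $\rho=\omega_1+\cdots+\omega_n$.

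Let $N$ be the group of upper unitriangular $\Z\times\Z$ matrices $g=(x_{ab})$ with $x_{a+n,b+n}=x_{ab}$. Its coordinate ring $R$ is the polynomial ring over $\Z$ in the $x_{ab}$ with $1\le a\le n$ and $a<b$. We give $x_{ab}$ the \term{length} $b-a$ and the \term{weight} $\alpha_a+\cdots+\alpha_{b-1}$. Each weight space $R_\beta$ has finite rank. The $n\times n$ matrix
\[
g(t)=\Big(\sum_{k\ge0}x_{a,b+kn}\,t^k\Big)_{1\le a,b\le n}
\]
identifies $N$ with the group of matrices over power series in $t$ that are upper unitriangular at $t=0$. Let $E_i(y)\in N$ have entry $y$ in the positions $(a,a+1)$ with $a\equiv i$, and no other nonzero entry off the diagonal.

\begin{definition}
For a polynomial $f$ on $N$, set
\[
\varepsilon_i(f)=\deg_y f(E_i(y)g)\qquad\text{and}\qquad\varepsilon_i^*(f)=\deg_y f(gE_i(y)).
\]
Given $\lambda,\mu\in\Z^n$, we say $f$ has \term{type} $(\lambda,\mu)$ if $\varepsilon_i(f)\le\lambda_i$ and $\varepsilon_i^*(f)\le\mu_i$ for all $i$. The \term{multiplicity space} $M_\beta(\lambda,\mu)$ consists of the $f\in R_\beta\otimes\Q$ of type $(\lambda,\mu)$ that are unchanged when $g(t)$ is multiplied by a scalar series with constant term $1$.
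\end{definition}

Types add under multiplication, and they are preserved by linear combinations and by reduction modulo a prime. The next statement is a form of the formula of Parthasarathy, Ranga Rao and Varadarajan \cite{PRV67}.

\begin{proposition}\label{prop:PRV}
For dominant $\lambda,\mu$, we have $c_{\lambda,\mu}(\beta)=\dim M_\beta(\lambda,\mu)$.
\end{proposition}

\begin{proof}
Let $\fn^-$ be the subalgebra of $\asl_n$ generated by the Chevalley generators $f_i$, and let $U$ be its enveloping algebra. By complete reducibility, $c_{\lambda,\mu}(\beta)$ is the dimension of the weight $\lambda+\mu-\beta$ part of the $\fn^-$-coinvariants of $V(\lambda)\otimes V(\mu)$. We have $V(\lambda)\cong U/\sum_iUf_i^{\lambda_i+1}$ by \cite[Corollary~10.4]{Kac90}. Applying the antipode to the first factor therefore identifies the coinvariants with
\begin{equation}\label{eq:quotient}
U\Big/\Big(\sum_if_i^{\lambda_i+1}U+\sum_iUf_i^{\mu_i+1}\Big).
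\end{equation}
The graded Lie algebra of $N$ over $\Q$ is the direct sum of its scalar part and its traceless part. By the loop realization of $\asl_n$, the traceless part is a rational form of $\fn^-$ in which $f_i$ is tangent to $E_i(y)$. The ring $R\otimes\Q$ is the graded dual of the enveloping algebra of the direct sum, so the polynomials invariant under scalars form the graded dual of $U$. Such a polynomial has type $(\lambda,\mu)$ exactly when it vanishes on the denominator of \eqref{eq:quotient}.
\end{proof}

Let $\fm\subset R\otimes\Q$ be the ideal generated by the variables. A polynomial has \term{order} at least $k$ if all of its monomials have degree at least $k$.

\begin{definition}
The space of \term{leading terms} $L^k_\beta(\lambda,\mu)$ consists of the degree $k$ components of the polynomials in $M_\beta(\lambda,\mu)\cap\fm^k$.
\end{definition}

By Proposition~\ref{prop:PRV}, we have
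\begin{equation}\label{eq:graded}
c_{\lambda,\mu}(\beta)=\sum_{k\ge0}\dim L_\beta^k(\lambda,\mu).
\end{equation}
For example, let $n=3$ and $\beta=\alpha_1+\alpha_2$. Then $M_\beta(\omega_1,\omega_2)$ is spanned by $x_{13}$ and $M_\beta(\omega_2,\omega_1)$ is spanned by $x_{13}-x_{12}x_{23}$. These spaces differ, but their leading terms agree. This happens in general.

\begin{lemma}\label{lem:flip}
We have $L^k_\beta(\lambda,\mu)=L^k_\beta(\mu,\lambda)$.
\end{lemma}

\begin{proof}
The $(a,b)$ entry of $g^{-1}$ has the same weight as $x_{ab}$ and is congruent to $-x_{ab}$ modulo $\fm^2$. If $f\in M_\beta(\lambda,\mu)\cap\fm^k$, then $(-1)^kf(g^{-1})$ lies in $M_\beta(\mu,\lambda)\cap\fm^k$ and has the same degree $k$ component as $f$.
\end{proof}

Invariance under scalars can always be restored after the fact.

\begin{lemma}\label{lem:scalar}
Let $f\in M_\beta(\lambda,\mu)\cap\fm^k$. If some $f'\in R_\beta\otimes\Q$ of type $(\lambda',\mu')$ is congruent to $f$ modulo $\fm^{k+1}$, then so is some element of $M_\beta(\lambda',\mu')$.
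\end{lemma}

\begin{proof}
The substitution $g(t)\mapsto(\det g(t))^{-1/n}g(t)$ defines a ring endomorphism $\pi$ of $R\otimes\Q$ that preserves weights and maps $\fm$ into $\fm$. It is a projection onto the polynomials invariant under scalars. It preserves types because each $E_i(y)$ has determinant $1$. Thus $\pi(f')\in M_\beta(\lambda',\mu')$, and $\pi(f')-f=\pi(f'-f)\in\fm^{k+1}$.
\end{proof}

\section{Solid minors}

Fix a positive even multiple $m=2d$ of $n$. Let $R^{(m)}\subset R$ be the subring generated by the $nm$ variables of length at most $m$.

\begin{definition}
For $i\in\Z/n\Z$ and $1\le k\le d$, define the \term{solid minors}
\begin{gather*}
A_{i,k}=\det(x_{i+1-r,\,i+c})_{1\le r,c\le k},\qquad
B_{i,k}=\det(x_{i-r,\,i+c})_{1\le r,c\le k},\\
C_i=\det(x_{i-r,\,i+c})_{0\le r,c\le d}.
\end{gather*}
Write $A_i=A_{i,d}$ and $B_i=B_{i,d}$. Let $A$, $B$ and $C$ be the products over all $i$ of the $A_i$, the $B_i$ and the $C_i$, and set $s=AB$.
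\end{definition}

All of these lie in $R^{(m)}$ and are homogeneous for the weight grading. Each variable of $R^{(m)}$ appears exactly once among the diagonal entries of the matrices defining the $A_i$ and $B_i$. Hence $s$ is homogeneous of degree $nm$, and it has the same weight as the product of all the variables, namely
\begin{equation}\label{eq:wt-s}
\wt(s)=\tfrac12m(m+1)\,\delta.
\end{equation}
The matrix defining $C_i$ has the block form $\left(\begin{smallmatrix}1&v_i\\u_i&H_i\end{smallmatrix}\right)$, where $\det H_i=B_i$. Thus
\begin{equation}\label{eq:schur}
C_i=B_i(1-w_i),\qquad w_i=v_iH_i^{-1}u_i,
\end{equation}
and $B_iw_i$ is a homogeneous polynomial of degree $d+1$. In particular, $C_i$ has the same weight as $B_i$, and its component of lowest degree is $B_i$. The types of the two minors are different.

\begin{lemma}\label{lem:types}
The minors $A_i$, $B_i$ and $C_i$ have types $(\omega_i,\omega_i)$, $(\omega_{i-1},\omega_i)$ and $(\omega_i,\omega_{i-1})$, respectively. Consequently each of $A$, $B$ and $C$ has type $(\rho,\rho)$.
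\end{lemma}

\begin{proof}
Consider a minor whose rows form an interval ending at $b$ and whose columns form an interval starting at $c$. Left multiplication by $E_j(y)$ adds $y$ times row $a+1$ to row $a$ for each $a\equiv j$, and row $a+1$ is itself unchanged because $n\ge2$. Only the operation with $a=b$ affects the minor, and it does so linearly. Similarly, right multiplication affects the minor only by adding a multiple of column $c-1$ to column $c$. So the minor has type $(\omega_b,\omega_{c-1})$.
\end{proof}

The smaller solid minors give a system of torus coordinates. Write $dx$ for the wedge product of the differentials of the variables of $R^{(m)}$.

\begin{lemma}\label{lem:torus}
Let $z_1,\ldots,z_{nm}$ be the minors $A_{i,k}$ and $B_{i,k}$ in any order. Then $R^{(m)}[z_1^{-1},\ldots,z_{nm}^{-1}]$ is the Laurent polynomial ring $\Z[z_1^{\pm1},\ldots,z_{nm}^{\pm1}]$, and
\[
\frac{dx}{s}=\pm\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_{nm}}{z_{nm}}.
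\]
\end{lemma}

\begin{proof}
Set $A_{i,0}=B_{i,0}=1$. The difference $A_{i,k}-x_{i+1-k,i+k}A_{i,k-1}$ involves only variables of length less than $2k-1$, and $B_{i,k}-x_{i-k,i+k}B_{i,k-1}$ involves only variables of length less than $2k$. By induction on length, every variable is a Laurent polynomial in the $z_j$ with integer coefficients. The Jacobian matrix is triangular with determinant $\pm\prod_{i,k}A_{i,k-1}B_{i,k-1}=\pm z_1\cdots z_{nm}/s$.
\end{proof}

Write $\CT(h)$ for the \term{constant term} of a Laurent polynomial $h$. We need the following criterion for constant terms to be nonzero.

\begin{theorem}[\cite{DK98}]\label{thm:DK}
Let $h$ be a complex Laurent polynomial in several variables whose Newton polytope contains the origin. Then $\CT(h^j)\ne0$ for some $j\ge1$.
\end{theorem}

The power $s^e$ has type $(2e\rho,2e\rho)$. We now construct a substitute for it of smaller type.

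\begin{proposition}\label{prop:slack}
For every positive integer $\kappa$, there are an integer $e\ge1$ and a polynomial $S\in R^{(m)}$ such that
\begin{itemize}
\item $S$ has weight $e\wt(s)$ and order at least $enm$;
\item $S$ has type $((2e-\kappa)\rho,(2e-\kappa)\rho)$;
\item the degree $enm$ component $\overline S$ of $S$ satisfies $\CT(\overline S/s^e)\ne0$ in the coordinates of Lemma~\ref{lem:torus}.
\end{itemize}
\end{proposition}

\begin{proof}
Let $D$ be the coefficient of $t^{m/n}$ in $\det g(t)$. It has weight $(m/n)\delta$, so it lies in $R^{(m)}$. It has type $(0,0)$, it vanishes at the identity, and its linear part is $\sum_ix_{i,i+m}$. By Lemma~\ref{lem:types} and \eqref{eq:schur}, the difference $B-C$ has type $(\rho,\rho)$, weight $\wt(B)$ and order at least $nd+1$, and its component of degree $nd+1$ is $B\sum_iw_i$. Set
\[
S_1=\big(A(B-C)\big)^{n(m-1)}D^{n(m+1)},\qquad e_1=n(m-1)+2.
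\]
By \eqref{eq:wt-s}, the weight of $S_1$ is $e_1\wt(s)$. Its order is at least
\[
n(m-1)(nm+1)+n(m+1)=e_1nm,
\]
and its type is $((2e_1-4)\rho,(2e_1-4)\rho)$. Dividing its degree $e_1nm$ component by $s^{e_1}$ gives
\[
h=s^{-2}\Big(\sum_iw_i\Big)^{n(m-1)}\Big(\sum_ix_{i,i+m}\Big)^{n(m+1)},
\]
which is a Laurent polynomial in the $z_j$ by Lemma~\ref{lem:torus}. The rotation $x_{ab}\mapsto x_{a+1,b+1}$ permutes the $z_j$ and fixes $h$.

We claim that $h\ge1$ at every rotation-invariant point of the torus with positive real coordinates. At such a point $x_{ab}=x_{b-a}$ for some real numbers $x_1,\ldots,x_m$. The symmetric matrices $(x_{r+c-1})_{1\le r,c\le d}$ and $(x_{r+c})_{1\le r,c\le d}$ have the $A_{i,k}$ and the $B_{i,k}$ as their leading principal minors. They are therefore positive definite, and so $x_1,\ldots,x_m>0$. Let $x_0$ be the common value of the $w_i$. The matrix $(x_{r+c})_{0\le r,c\le d}$ is positive semidefinite, since the Schur complement of its positive definite lower block is zero. The principal $2\times2$ minors of these matrices give
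\[
x_l^2\le x_{l-1}x_{l+1}\qquad(1\le l\le m-1).
\]
Hence $x_0>0$ and $x_l\le x_0^{1-l/m}x_m^{l/m}$. By Hadamard's inequality,
\[
0<s\le(x_1x_2\cdots x_m)^n\le x_0^{n(m-1)/2}\,x_m^{n(m+1)/2}.
\]
Since $h=s^{-2}(nx_0)^{n(m-1)}(nx_m)^{n(m+1)}$, the claim follows.

Suppose the Newton polytope of $h$ does not contain the origin. Then some real vector $(a_1,\ldots,a_{nm})$ has positive inner product with every exponent of $h$. By averaging, we may take this vector to be invariant under rotation. At the points $z_j=y^{a_j}$, the value of $h$ tends to $0$ as $y\to0^+$, which contradicts the claim.

Thus the Newton polytope of $h^\kappa$ contains the origin. Theorem~\ref{thm:DK} applied to $h^\kappa$ gives an integer $j\ge\kappa$ with $\CT(h^j)\ne0$. Take $S=S_1^j$ and $e=je_1$.
\end{proof}

\section{Leading terms}

Let $p$ be a prime. On a polynomial ring $\F_p[y_1,\ldots,y_r]$, the \term{trace} is the linear map $\Tr$ that sends $\prod_jy_j^{pa_j+p-1}$ to $\prod_jy_j^{a_j}$ and kills all other monomials. It satisfies $\Tr(G^pF)=G\Tr(F)$. The \term{Cartier operator} on rational differential forms of top degree is defined by
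\[
\mathcal C(G^{-p}F\,dy_1\wedge\cdots\wedge dy_r)=G^{-1}\Tr(F)\,dy_1\wedge\cdots\wedge dy_r.
\]
It is intrinsic: every choice of algebraically independent generators of the field $\F_p(y_1,\ldots,y_r)$ gives the same operator \cite[\S1.3]{BK05}. From now on, $\Tr$ denotes the trace on $R^{(m)}\otimes\F_p$ with respect to the variables $x_{ab}$.

\begin{lemma}\label{lem:trace-type}
If $F\in R^{(m)}\otimes\F_p$ has type $(p\lambda+(2p-2)\rho,\;p\mu+(2p-2)\rho)$, then $\Tr(F)$ has type $(\lambda,\mu)$.
\end{lemma}

\begin{proof}
Write $g=E_i(y)g'$ with $y=x_{i,i+1}$, so that the $(i,i+1)$ entry of $g'$ is zero. Every other entry of $g'$ differs from the corresponding entry of $g$ by a polynomial in shorter variables. Hence $y$ and the remaining entries of $g'$ of length at most $m$ are polynomial coordinates on $R^{(m)}\otimes\F_p$ with Jacobian $1$, and $\Tr$ is also the trace in these coordinates. In these coordinates $\varepsilon_i$ is the degree in $y$. Therefore
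\[
p\,\varepsilon_i(\Tr F)+p-1\le\varepsilon_i(F)\le p\lambda_i+2p-2,
\]
which forces $\varepsilon_i(\Tr F)\le\lambda_i$. The factorization $g=g'E_i(y)$ gives the bound on $\varepsilon_i^*$ in the same way.
\end{proof}

\begin{lemma}\label{lem:trace-CT}
Let $P\in R^{(m)}$ and $e\ge0$. For all sufficiently large primes $p$, we have $\Tr(Ps^{p-1-e})=\CT(P/s^e)$ in $R^{(m)}\otimes\F_p$.
\end{lemma}

\begin{proof}
Set $h=P/s^e$ and $\Omega=dx/s$. By Lemma~\ref{lem:torus}, we may compute the Cartier operator in the coordinates $z_j$. It sends $z^a\Omega$ to $z^{a/p}\Omega$ if $p$ divides the vector $a$, and to zero otherwise. For large $p$, this gives $\mathcal C(h\Omega)=\CT(h)\,\Omega$. Thus
\[
\Tr(Ps^{p-1-e})\,dx=\mathcal C(s^ph\Omega)=s\CT(h)\,\Omega=\CT(h)\,dx.\qedhere
\]
\end{proof}

The trace lets us interpolate between two types and then round the result.

\begin{definition}
A vector $\tau\in\Z^n$ is a \term{rounding} of $\gamma\in\Z^n$ if
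\begin{equation}\label{eq:rounding}
\tau=\sigma\gamma+\sum_i\theta_i(\omega_i-\omega_{i-1})
\end{equation}
for some real numbers $0\le\sigma\le1$ and $0\le\theta_i<1$.
\end{definition}

\begin{theorem}\label{thm:rounding}
If $\tau$ is a rounding of $\gamma$, then for all $\lambda,\mu,\beta$ and $k$,
\[
L_\beta^k(\lambda,\mu)\cap L_\beta^k(\lambda+\gamma,\mu-\gamma)\subseteq L_\beta^k(\lambda+\tau,\mu-\tau).
\]
\end{theorem}

\begin{proof}
Let $f_0\in M_\beta(\lambda,\mu)$ and $f_1\in M_\beta(\lambda+\gamma,\mu-\gamma)$ have order at least $k$ and the same degree $k$ component $\overline f$. After multiplying both by a common integer, we may assume they have integer coefficients. Choose $m$ at least as large as the height of $\beta$, so that $R_\beta\subset R^{(m)}$. Take $S$ and $e$ from Proposition~\ref{prop:slack} with $\kappa=1+\max_i|\gamma_i|$, and let $c$ be the nonzero integer $\CT(\overline S/s^e)$. None of these choices depends on a prime.

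Now let $p$ be a large prime. With $\sigma$ and $\theta_i$ as in \eqref{eq:rounding}, set $b=\lfloor p\sigma\rfloor$ and $b_i=\lfloor p\theta_i\rfloor$. Since $\theta_i<1$, we have $b_i\le p-1-e$ for large $p$. Consider the polynomial
\[
F=f_0^{\,p-b}f_1^{\,b}\;S\;A^{p-1-e}\prod_iB_i^{\,p-1-e-b_i}C_i^{\,b_i}
\]
in $R^{(m)}\otimes\F_p$. We determine the weight, the type and the leading term of $\Tr(F)$.

The weight of $F$ is $p\beta+(p-1)\wt(s)$. Since $\wt(s)$ is the weight of the product of all the variables, $\Tr(F)$ has weight $\beta$.

For the type, set
\[
\eta=b\gamma+\sum_ib_i(\omega_i-\omega_{i-1})-p\tau.
\]
By \eqref{eq:rounding}, we have $|\eta_i|\le|\gamma_i|+1\le\kappa$. By Lemma~\ref{lem:types} and Proposition~\ref{prop:slack}, $F$ has type
\[
\big(p(\lambda+\tau)+\eta+(2p-2-\kappa)\rho,\;\;p(\mu-\tau)-\eta+(2p-2-\kappa)\rho\big).
\]
Lemma~\ref{lem:trace-type} shows that $\Tr(F)$ has type $(\lambda+\tau,\mu-\tau)$.

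The order of $F$ is at least $pk+(p-1)nm$. By \eqref{eq:schur}, its component of this degree is $\overline f^{\,p}\,\overline S\,s^{p-1-e}$. The trace sends every monomial of higher degree to zero or to a monomial of degree greater than $k$. So $\Tr(F)$ has order at least $k$, and by Lemma~\ref{lem:trace-CT} its degree $k$ component is
\[
\Tr\big(\overline f^{\,p}\,\overline S\,s^{p-1-e}\big)=c\,\overline f.
\]

Finally, consider the conditions that a polynomial of weight $\beta$ have type $(\lambda+\tau,\mu-\tau)$ and agree with $f_0$ in degrees at most $k$. They form a finite system of linear equations over $\Z$ in the coefficients of the polynomial. For every large prime $p$, this system has the solution $c^{-1}\Tr(F)$ over $\F_p$. The rank of an integer matrix is the same over $\Q$ as over $\F_p$ for large $p$, so the system has a rational solution. Lemma~\ref{lem:scalar} now gives $\overline f\in L_\beta^k(\lambda+\tau,\mu-\tau)$.
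\end{proof}

It remains to reach every pair allowed by \eqref{eq:order} through a sequence of roundings. A \term{potential} for $\gamma\in\Z^n$ is a function $G:\Z\to\Z$ with $G(a+1)-G(a)=\gamma_a$. If $\gamma$ has level $\ell$, then $G(a+n)=G(a)+\ell$. Write $\tau\preceq\gamma$ if, for all $a<b$, the sum $\tau_a+\cdots+\tau_{b-1}$ lies weakly between $0$ and $\gamma_a+\cdots+\gamma_{b-1}$. If $T$ is a potential for $\tau$, this says that both $T$ and $G-T$ are weakly increasing functions of $G$.

When $\lambda+\mu=\lambda'+\mu'$, the inequalities \eqref{eq:order} are equivalent to
\begin{equation}\label{eq:between}
\lambda'-\lambda\preceq\mu-\lambda.
\end{equation}
Indeed, they say that $\lambda'(\alpha^\vee)$ lies weakly between $\lambda(\alpha^\vee)$ and $\mu(\alpha^\vee)$, which is the required condition whenever $n\nmid b-a$. Taking $b=a+1+jn$, dividing by $j$ and letting $j\to\infty$ gives the condition for the levels, and hence for $n\mid b-a$.

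\begin{lemma}\label{lem:steps}
If $0\ne\tau\preceq\gamma$, then $\gamma$ has a nonzero rounding $\tau'$ such that $\tau'\preceq\tau$ and $\tau-\tau'\preceq\gamma-\tau'$.
\end{lemma}

\begin{proof}
Choose potentials $G$ and $T$ for $\gamma$ and $\tau$. Write $T=\phi\circ G$, where $\phi$ is weakly increasing on the set $Y=G(\Z)$. Since $\tau\ne0$, there are consecutive elements $u<v$ of $Y$ with $\phi(u)<\phi(v)$. Let $\ell$ be the level of $\gamma$. If $\ell\ne0$, set $q=|\ell|$. If $\ell=0$, then $Y$ is finite, and we take any integer $q>\max Y-\min Y$. Define
\[
\phi'(y)=\Big\lfloor\frac{y-v}{q}\Big\rfloor,\qquad T'=\phi'\circ G.
\]
The fractional part $\theta_a$ of $(G(a)-v)/q$ depends only on $a$ modulo $n$, and
\[
T'(a+1)-T'(a)=\gamma_a/q+\theta_a-\theta_{a+1}.
\]
Thus $T'$ is a potential for a rounding $\tau'$ of $\gamma$. It is nonzero because $\phi'(u)<\phi'(v)$.

We claim that $\phi-\phi'$ is weakly increasing on $Y$. If $\ell=0$, then $\phi'$ increases by $1$ from $u$ to $v$, and it is constant across all other consecutive pairs of $Y$. If $\ell\ne0$, then $Y$ and the increments of $\phi$ are invariant under translation by $q$. In this case $\phi'$ increases by $1$ from $u+jq$ to $v+jq$ for each $j\in\Z$, and it is constant across all other consecutive pairs. In both cases $\phi$ increases by at least $1$ wherever $\phi'$ increases, which proves the claim.

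Hence $T'$, $T-T'$ and $G-T$ are all weakly increasing functions of $G$. Over any interval, no two of their increments have opposite signs. This gives $\tau'\preceq\tau$ and $\tau-\tau'\preceq\gamma-\tau'$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\lambda,\mu,\lambda',\mu'$ be dominant integral weights of $\asl_n$ that satisfy \eqref{eq:order} for every positive real root. Then
\[
L_\beta^k(\lambda,\mu)\subseteq L_\beta^k(\lambda',\mu')
\]
for all $\beta$ and $k$. In particular, $c_{\lambda,\mu}(\beta)\le c_{\lambda',\mu'}(\beta)$ for all $\beta$, and there is an embedding of $\asl_n$-modules
\[
V(\lambda)\otimes V(\mu)\hookrightarrow V(\lambda')\otimes V(\mu').
\]
\end{theorem}

\begin{proof}
Fix $\overline f\in L_\beta^k(\lambda,\mu)$, and let $X$ be the set of $\xi\in\Z^n$ such that $\overline f\in L_\beta^k(\xi,\lambda+\mu-\xi)$. We claim that if $\xi$ and $\xi+\gamma$ lie in $X$ and $\tau\preceq\gamma$, then $\xi+\tau$ lies in $X$.

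We argue by induction on $\sum_i|\tau_i|$, the case $\tau=0$ being trivial. If $\tau\ne0$, take $\tau'$ from Lemma~\ref{lem:steps}. Theorem~\ref{thm:rounding} gives $\xi+\tau'\in X$. Since $0\ne\tau'\preceq\tau$, we have $\sum_i|\tau_i-\tau_i'|<\sum_i|\tau_i|$. The inductive hypothesis, applied to $\xi+\tau'$, $\gamma-\tau'$ and $\tau-\tau'$, gives $\xi+\tau\in X$.

The set $X$ contains $\lambda$, and it contains $\mu$ by Lemma~\ref{lem:flip}. By \eqref{eq:between} and the claim, it contains $\lambda'$. This proves the inclusion. The inequality follows from \eqref{eq:graded}, and the embedding follows from complete reducibility.
\end{proof}

\section{Character inequalities}

Write $\chi_\lambda$ for the character of $V(\lambda)$. Write $P\le Q$ if $Q-P$ is a sum, possibly infinite, of such characters with nonnegative coefficients. Two choices of weights in Theorem~\ref{thm:main} give the affine form of Okounkov's conjecture and an exchange inequality.

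\begin{corollary}\label{cor:concave}
For dominant integral weights $\lambda,\mu,\nu$ of $\asl_n$, we have
\[
\chi_\lambda\,\chi_{\lambda+\mu+\nu}\le\chi_{\lambda+\mu}\,\chi_{\lambda+\nu}.
\]
If $(\lambda+\mu)/2$ is integral, then also $\chi_\lambda\chi_\mu\le\chi_{(\lambda+\mu)/2}^2$.
\end{corollary}

For example, let $\Lambda_0$ be the basic weight. For $l\ge k+2$, the first inequality gives
\[
V(k\Lambda_0)\otimes V(l\Lambda_0)\hookrightarrow V((k+1)\Lambda_0)\otimes V((l-1)\Lambda_0).
\]
So every coefficient of every branching function of this product weakly increases as the two levels approach each other.

Repeated use of the theorem compares products with any number of factors.

\begin{corollary}
Let $\lambda^1,\ldots,\lambda^r$ be dominant integral weights of $\asl_n$ whose average $\nu$ is integral. Then $\chi_{\lambda^1}\cdots\chi_{\lambda^r}\le\chi_\nu^{\,r}$.
\end{corollary}

\begin{proof}
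Let $\gamma=\lambda^j-\lambda^i$ have level $\ell$ and potential $G$. For any positive integer $q$ dividing $\ell$, the function $\lfloor G/q\rfloor$ is a potential for some $\tau\preceq\gamma$. The weights $\lambda^i+\tau$ and $\lambda^j-\tau$ are dominant. By Theorem~\ref{thm:main}, substituting them for $\lambda^i$ and $\lambda^j$ weakly increases the product.

If $\ell\ge2$, take $q=\ell$. Then $\tau$ has level $1$, and the sum of the squares of the levels decreases. After finitely many such steps any two levels differ by at most $1$, so they are all equal because their average is an integer. From then on $\ell=0$, and we take $q=2$. Each $\tau_a$ is within $1/2$ of $\gamma_a/2$, so the sum of the squares of all labels decreases whenever some $|\gamma_a|\ge2$. After finitely many steps corresponding labels differ by at most $1$, so they equal the labels of $\nu$. The weights now differ from $\nu$ by multiples of $\delta$ with sum zero, and the product of their characters is $\chi_\nu^{\,r}$.
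\end{proof}

Finally, we recover the original conjecture of Lam, Postnikov and Pylyavskyy.

\begin{corollary}[\cite{Spe26}]
If dominant integral weights of $\mathfrak{sl}_n$ satisfy \eqref{eq:order}, then $V(\lambda)\otimes V(\mu)$ embeds in $V(\lambda')\otimes V(\mu')$.
\end{corollary}

\begin{proof}
Extend the four weights to dominant weights of $\asl_n$ of the same large level. Then $\lambda'-\lambda$ and $\mu-\lambda$ have level zero. Their potentials are periodic, so \eqref{eq:between} follows from the cases $1\le a<b\le n$, which hold by hypothesis. If $\beta$ does not involve $\alpha_n$, then \eqref{eq:quotient} shows that $c_{\lambda,\mu}(\beta)$ is the corresponding multiplicity for $\mathfrak{sl}_n$. Now apply Theorem~\ref{thm:main}.
\end{proof}

Our proof shows that $c_{\lambda',\mu'}(\beta)-c_{\lambda,\mu}(\beta)$ is the dimension of the graded space $\bigoplus_kL_\beta^k(\lambda',\mu')/L_\beta^k(\lambda,\mu)$. It does not exhibit combinatorial objects counted by this difference. An explicit description of the initial monomials of the spaces $L_\beta^k(\lambda,\mu)$ would provide them.

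\begin{thebibliography}{99}

\bibitem{BK05} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math., vol.~231, Birkh\"auser, 2005.

\bibitem{CFS14} V.~Chari, G.~Fourier, and D.~Sagaki, \emph{Posets, tensor products and Schur positivity}, Algebra Number Theory \textbf{8} (2014), 933--961.

\bibitem{DP07} G.~Dobrovolska and P.~Pylyavskyy, \emph{On products of $\mathfrak{sl}_n$ characters and support containment}, J. Algebra \textbf{316} (2007), 706--714.

\bibitem{DK98} J.~J. Duistermaat and W.~van der Kallen, \emph{Constant terms in powers of a Laurent polynomial}, Indag. Math. (N.S.) \textbf{9} (1998), 221--231.

\bibitem{FL99} B.~Feigin and S.~Loktev, \emph{On generalized Kostka polynomials and the quantum Verlinde rule}, Amer. Math. Soc. Transl. Ser. 2 \textbf{194} (1999), 61--79.

\bibitem{GKO86} P.~Goddard, A.~Kent, and D.~Olive, \emph{Unitary representations of the Virasoro and super-Virasoro algebras}, Comm. Math. Phys. \textbf{103} (1986), 105--119.

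\bibitem{Kac90} V.~G. Kac, \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem{LMP98} V.~Lakshmibai, V.~B. Mehta, and A.~J. Parameswaran, \emph{Frobenius splittings and blow-ups}, J. Algebra \textbf{208} (1998), 101--128.

\bibitem{LPP07} T.~Lam, A.~Postnikov, and P.~Pylyavskyy, \emph{Schur positivity and Schur log-concavity}, Amer. J. Math. \textbf{129} (2007), 1611--1622.

\bibitem{LT11} N.~Lauritzen and J.~F. Thomsen, \emph{Maximal compatible splitting and diagonals of Kempf varieties}, Ann. Inst. Fourier \textbf{61} (2011), 2543--2575.

\bibitem{MR85} V.~B. Mehta and A.~Ramanathan, \emph{Frobenius splitting and cohomology vanishing for Schubert varieties}, Ann. of Math. (2) \textbf{122} (1985), 27--40.

\bibitem{Oko97} A.~Okounkov, \emph{Log-concavity of multiplicities with application to characters of $U(\infty)$}, Adv. Math. \textbf{127} (1997), 258--282.

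\bibitem{PRV67} K.~R. Parthasarathy, R.~Ranga Rao, and V.~S. Varadarajan, \emph{Representations of complex semi-simple Lie groups and Lie algebras}, Ann. of Math. (2) \textbf{85} (1967), 383--429.

\bibitem{Spe26} D.~E. Speyer, \emph{$L$-log-concavity and a proof of the conjecture of Lam, Postnikov and Pylyavskyy}, preprint, 2026.

\end{thebibliography}

\end{document}
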